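\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\epsilon}
\newcommand{\notimm}{\not\subseteq}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title[Nonimmersions implied by the Hopf construction]
{Nonimmersions of $RP^n$ implied by the Hopf construction, and their sharpness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{immersion, projective space, Morava $E$-theory, Segal conjecture}
\subjclass[2020]{57R42, 55N20, 55Q91}

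\begin{abstract}
We improve both parts of the tmf nonimmersion theorem of Bruner, Davis, and
Mahowald by one dimension, and remove its divisibility hypothesis. We also
improve Davis's general nonimmersion theorem by one dimension in both source
and target, for every parameter $m$ with at least four 1's in its binary
expansion. The obstruction is a secondary invariant of the Hopf construction
of an axial map.

Then we use the Segal conjecture to produce immersions which meet these
bounds. This determines the exact immersion dimension of $RP^n$ for infinite
families of $n$ with arbitrarily many 1's in their binary expansions.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}
Write $P^n$ for real projective space, $\al(m)$ for the sum of the binary
digits of $m$, and $\subseteq$ for ``immerses in.'' The following theorem of
Bruner, Davis, and Mahowald \cite{BDM} was obtained using tmf. Its proof was
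completed in \cite{DM}.

\begin{thm}[{\cite[1.1]{DM}}]\label{old}
Let $h\ge1$, and suppose $2^{\lceil\log_2h\rceil}$ divides $M$.
\begin{itemize}
\item If $\al(M)=4h-1$, then $P^{8M+8h+2}\notimm\R^{16M-8h+10}$.
\item If $\al(M)=4h-2$, then $P^{8M+8h}\notimm\R^{16M-8h+12}$.
\end{itemize}
\end{thm}

Our nonimmersion theorem is as follows.

\begin{thm}\label{main}
Let $\al=\al(m)$.
\begin{itemize}
\item[a.] If $\al\ge4$, then $P^{2m+2\al-3}\notimm\R^{4m-2\al+1}$.
\item[b.] If $m>0$ is even and $\al\equiv0$ mod $4$, then
$P^{2m+2\al-2}\notimm\R^{4m-2\al+3}$.
\item[c.] If $m$ is even and $\al\equiv3$ mod $4$, then
$P^{2m+2\al-3}\notimm\R^{4m-2\al+2}$.
\end{itemize}
\end{thm}

The choice $m=4M+2$ in (b) and (c) strengthens every case of \ref{old}, and
needs no divisibility of $M$.

\begin{cor}\label{cor}
Let $h\ge1$.
\begin{itemize}
\item If $\al(M)=4h-1$, then $P^{8M+8h+2}\notimm\R^{16M-8h+11}$.
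\item If $\al(M)=4h-2$, then $P^{8M+8h-1}\notimm\R^{16M-8h+12}$.
\end{itemize}
\end{cor}

The standard of comparison is Davis's theorem \cite{D84} that
$P^{2m+2\al-2}\notimm\R^{4m-2\al}$ for all $m$. Part (a) improves both of its
dimensions at once. Earlier improvements required congruence conditions or
particular values of $\al$. For certain $(m,\al)$ mod 8, Kitchloo and Wilson
\cite{KW} raised the Euclidean dimension by 2, and Banerjee \cite{Ba} raised it
by 1. Parts (b) and (c) go one dimension beyond results of the first kind, and
(a) strengthens Banerjee's when $\al\ge4$. Part (a) also contains part (b) of
Davis's later tmf theorem \cite[1.1]{D11} and strengthens its parts (a), (d),
and (e). We do not recover \cite[1.1(c)]{D11}, the result of \cite{DZ} for
$P^{16n+10}$, or James's results \cite{Ja} for $P^{2^e-1}$ with $e$ large.

In low dimensions we obtain
$$P^{47}\notimm\R^{84},\qquad P^{55}\notimm\R^{100},\qquad
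P^{113}\notimm\R^{209},\qquad P^{122}\notimm\R^{227}.$$
The corresponding results of \cite{KW,DM,D11} have $P^{48}$, $P^{56}$,
$\R^{207}$, and $\R^{226}$, respectively.

It is natural to ask how much further such theorems can be pushed. Our second
result shows that the Euclidean dimensions in \ref{main}.a and \ref{main}.b
cannot be raised.

\begin{thm}\label{imm}
For each $\al\ge2$ there is an integer $k(\al)$ such that, if $\al(m)=\al$ and
$2^{k(\al)}$ divides $m$, then
$$\begin{array}{ll}
P^{2m+2\al-2}\subseteq\R^{4m-2\al+4}&\text{if }\al\equiv0\text{ mod }4,\\
P^{2m+2\al-2}\subseteq\R^{4m-2\al+2}&\text{if }\al\equiv1\text{ mod }4,\\
P^{2m+2\al-3}\subseteq\R^{4m-2\al+2}&\text{if }\al\equiv2\text{ mod }4,\\
P^{2m+2\al-4}\subseteq\R^{4m-2\al+3}&\text{if }\al\equiv3\text{ mod }4.
\end{array}$$
By Theorem \ref{main}, the first three immersions are best possible when
$\al\ge4$.
\end{thm}

These are immersions of $P^n$ in dimension $2n-6\al(n)+O(\log\al(n))$, whereas
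Milgram's general immersions \cite{Mi} are in dimension $2n-\al(n)-O(1)$. We
know of no earlier family with $\al(n)$ unbounded for which the immersion
dimension has been determined. Our proof gives no explicit value of $k(\al)$.
We do not settle whether \ref{main}.c is sharp, and we obtain no immersions for
general $m$, in particular none for the values $m=4M+2$ of \ref{cor}.

In Section \ref{pfsec}, we deduce Theorem \ref{main} from two congruences
imposed by an axial map. Section \ref{Esec} contains the calculations in Morava
$E$-theory which they require, and in Section \ref{Hopfsec} we prove the
congruences. Theorem \ref{imm} is proved in Section \ref{immsec}.

Several of the ideas have antecedents. The Hopf construction of a nonsingular
map was studied by Lam \cite{Lam}. Comparing a height 2 theory with $K$-theory
modulo integral classes is the idea of Laures's $f$-invariant \cite{Lau} and of
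the invariant of Bunke and Naumann \cite{BN}. The decomposition
(\ref{split}) is a case of the character theory of \cite{HKR}. Real-oriented
theories were first applied to this problem in \cite{KW}. The classes $b_j$ of
Section \ref{immsec} span the Steinberg module which appears in \cite{AGM}.

\section{Proof of Theorem \ref{main}}\label{pfsec}
Let $V=\Z/2\times\Z/2$, with nontrivial real characters $\sigma_1$, $\sigma_2$,
and $\sigma_3=\sigma_1\sigma_2$, and let $H_j=\ker\sigma_j$. A triple of
integers $W=(A_1,A_2,A_3)$ denotes the virtual representation
$\sum A_j\sigma_j$, or the associated virtual bundle over
$BV=P^\infty\times P^\infty$. Its dimension is $|W|$.

For positive $A,B,N$, we call $(A,B,-N)$ \emph{axial} if there is a $V$-map
$$S(A\sigma_1)\times S(B\sigma_2)\to S(N\sigma_3),$$
or equivalently an axial map $P^{A-1}\times P^{B-1}\to P^{N-1}$. This property
persists when $A$ or $B$ is decreased. An immersion of $P^n$ in $\R^k$ embeds
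$n+1$ copies of the Hopf bundle in a trivial bundle of rank $k+1$, and so makes
$(n+1,n+1,-k-1)$ axial. The converse holds for $k>n$ by \cite{AGJ}.

The next theorem will be proved in Section \ref{Hopfsec}.

\begin{thm}\label{cong}
Let $p,q\ge0$.
\begin{itemize}
\item[a.] If $i\ge3$ and $2(p+i,\ q+i,\ i-p-q-1)$ is axial, then
$\binom{p+q}p\equiv0$ mod $2^{i+1}$.
\item[b.] Let $(d_1,d_2,d_3)=(p+i,\ q+i,\ i-p-q-2)$. Define
$k_j,\eps_j\in\{0,1\}$ by $k_j\equiv d_j$ and $\eps_j\equiv(d_j+k_j)/2$ mod
$2$. Assume that $i\ge3$, or that $i=2$ and some $d_j$ is odd. If
$(2d_1+k_1,\ 2d_2+k_2,\ 2d_3+k_3)$ is axial, then
$$\eps_1\tbinom{p+q+1}{p+1}+\eps_2\tbinom{p+q+1}{p}\equiv
\eps_3\tbinom{p+q}p\mod 2^{i+1}.$$
\end{itemize}
\end{thm}

Let $\nu$ denote the exponent of 2. Put $i=\al-1$ and $c=\binom{2m-1}{m}$.
Since $\nu\binom{2m}m=\al$, we have $\nu(c)=i$.

An immersion as in \ref{main}.a would make
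$(2m+2\al-2,\ 2m+2\al-4,\ 2\al-4m-2)$ axial. This is the triple of
\ref{cong}.a with $(p,q)=(m,m-1)$, and so $2^{i+1}$ would divide $c$, a
contradiction.

For the other two parts, take $(p,q)=(m-1,m)$ in \ref{cong}.b, so that
$$(d_1,d_2,d_3)=(m+\al-2,\ m+\al-1,\ \al-2m-2).$$
As $m$ is even, the triple $(2d_j+k_j)$ is
$$\begin{array}{ll}
(2m+2\al-4,\ 2m+2\al-1,\ 2\al-4m-4)&\text{if }\al\equiv0\text{ mod }4,\\
(2m+2\al-3,\ 2m+2\al-2,\ 2\al-4m-3)&\text{if }\al\equiv3\text{ mod }4.
\end{array}$$
In each case the supposed immersion makes this triple axial, and $\eps_3=1$.
If $\al=3$, then $i=2$ and $d_1$ is odd, so \ref{cong}.b still applies. The
binomial coefficients on the left side of the congruence are $2c$ and
$2mc/(m+1)$, both divisible by $2^{i+1}$. The right side is $c$, which is not.
This contradiction proves \ref{main}.b and \ref{main}.c.

\section{$E$-cohomology of $P^\infty\times P^\infty$}\label{Esec}
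In this section we prove a residue formula for $E^0(BV)$, compare $E$ with
$K$-theory, and compute one differential. Throughout, $\Z_2$ denotes the 2-adic
integers.

Let $E$ be the Lubin--Tate spectrum of the formal group of the curve
$Y^2+Y=X^3$ over $\F_2$. As in \cite{Re}, $E_0=\Z_2[[v]]$, and the universal
deformation is the formal group of $Y^2+vXY+Y=X^3$, with coordinate $t=X/Y$. We
use periodicity to place Euler and Thom classes of complex bundles in degree 0.

A point of order 2 satisfies $2Y+vX+1=0$, hence $-Y^2=X^3$, hence
$t^3-vt-2=0$. Thus $E^0(P^\infty)=E_0[t]/(t(t^3-vt-2))$, and $\cO:=E^0(BV)$ is
the tensor square of this ring over $E_0$. Let $x_1,x_2,x_3\in\cO$, also
written $x,y,z$, be the Euler classes of the complex line bundles $2\sigma_j$.
Sorting the homomorphisms from the dual of $V$ to the 2-torsion of the curve
according to their kernels gives
\begin{equation}\label{split}
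\cO[\tfrac12]=(E_0\times C\times C\times C\times D)[\tfrac12],\qquad
F=(F_0,F_1,F_2,F_3,F_D).
\end{equation}
Here $C=E_0[t]/(t^3-vt-2)$, and $(F_0,F_j)$ is the restriction of $F$ to
$BH_j$. In the $j$th copy of $C$, $x_j$ is 0 and the other two Euler classes
are $t$. The ring $D$ is the splitting algebra of the cubic, with roots
$x,y,z$. Eliminating $v$, we find
$$D=\Z_2[[x,y,z]]/(x+y+z,\ xyz-2).$$

We define $\Q_2$-linear maps $\rho_j:D[\frac12]\to\Q_2$ by taking residues on
the projective line $x+y+z=0$. For a Laurent monomial $f$ in $x,y,z$ of degree
$3k-2$, let
$$\rho_j(f)=2^k\Res_{x_j=0}\frac{f\cdot(y\,dx-x\,dy)}{(xyz)^k}\in2^k\Z,$$
and let $\rho_j$ vanish on monomials of other degrees. This respects both
relations and extends continuously to power series. The residue theorem gives
$\rho_1+\rho_2+\rho_3=0$. Setting $y=1$, we compute that for $p,q\ge0$,
\begin{equation}\label{binom}
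\tfrac12\rho_1\bigl(x^{-p-i}y^{-q-i}z^{p+q+1-i}\bigr)
=(-1)^{p+q}2^{-i}\tbinom{p+q}p.
\end{equation}

Let $\cB$ be the 2-adic completion of $E_0[v^{-1}]$. By Hensel's lemma there is
a unique $w\in\cB$ with $w^3+vw^2=4$ and $w\equiv v$ mod 2, and $\cB$ is also
the 2-adic completion of $\Z_2[[w]][w^{-1}]$. With $s=w^{-3}$, we have
\begin{equation}\label{vw}
v=-w(1-4s),\qquad dv/dw=-(1+8s).
\end{equation}
We map $C$ to $\cB$ by $t\mapsto2/w$, so that $t^2-v\mapsto w$. Let
$\res:\cB[\frac12]\to\Q_2$ be the coefficient of $w^{-1}$.

\begin{lem}\label{local}
Let $F\in\cO[\frac12]$ and $j\in\{1,2,3\}$. If $x_l^nF\in\cO$ for some $l\ne j$
and $n\ge0$, then $\frac12\rho_j(F_D)\equiv\frac12\res(F_j)$ mod $2\Z_2$.
\end{lem}
\begin{proof}
Permuting the variables changes the $\rho$'s only by signs, and we will see
that both sides lie in $\Z_2$. So we may take $j=1$ and $l=2$. Both sides are
continuous functions of $y^nF\in\cO$. On both components involved, $y$ is
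invertible and $v=y^2-2y^{-1}$. It therefore suffices to consider monomials
$x^ay^b$ with $a\ge0$ and $b\in\Z$.

The right side is 1 for the monomial $y$, and 0 for all the others. The left
side is 0 unless $a+b=3k-2$ with $k>a$, since otherwise there is no pole. It is
even if $k\ge2$. This leaves only the monomial $y$, for which it is $-1$.
\end{proof}

For a torsion-free $\Z_2$-algebra $S$, let $R_S=S\otimes R(V)$. Evaluating
characters at the identity and at the generators of $H_1,H_2,H_3$ identifies
\begin{equation}\label{lattice}
R_S=\bigl\{(G_0,\ldots,G_3)\in S^4:\ G_h\equiv G_0\text{ mod }2,\ \
\textstyle\sum G_h\equiv0\text{ mod }4\bigr\}.
\end{equation}
In particular $4S^4\subset R_S$. For $G\in\cB[\frac12]^4$, let
$$r(G)=\tfrac12\res(G_0+G_1+G_2+G_3+8sG_0).$$

\begin{prop}\label{recip}
Let $F,\ell\in\cO[\frac12]$, with $\ell_0=\cdots=\ell_3=0$. Suppose that
$y^n(F-\ell)\in\cO$ and $x^nF\in\cO$ for some $n$, and that
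$(F_0,\ldots,F_3)\equiv G$ mod $R_{\cB}$. Then
$\frac12\rho_1(\ell_D)\equiv-r(G)$ mod $2\Z_2$.
\end{prop}
\begin{proof}
Apply \ref{local} to $F-\ell$ with $j=1$ and to $F$ with $j=2,3$, and add. The
result is $-\frac12\rho_1(\ell_D)\equiv\frac12\res(F_1+F_2+F_3)$. Since $F_0$
is a power series in $v$ and each $v^n\,dv$ is exact, (\ref{vw}) gives
$\res((1+8s)F_0)=0$. Thus the right side is $r(F_0,\ldots,F_3)$. Finally,
$r(R_{\cB})\subset2\Z_2$ by (\ref{lattice}).
\end{proof}

The element $G$ will come from $K$-theory. Let $K$ be 2-adic complex
$K$-theory, let $E'$ be the 2-completion of $E\wedge K$, and let
$\Gamma=\pi_0E'$. By Landweber exactness, $E'$ is even periodic and $\Gamma$ is
the completion of the ring which classifies isomorphisms from our formal group
to the multiplicative group. It is torsion-free, and $\Gamma/2$ is a nonzero
ind-\'etale algebra over $\F_2((v))=\cB/2$. Hence $\cB\subset\Gamma$ and
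$\Gamma\cap\cB[\frac12]=\cB$. In particular, elements of $\cB[\frac12]^4$ which
are congruent mod $R_\Gamma$ are congruent mod $R_{\cB}$.

We have $E'^0(BV)=R_\Gamma$. The $K$-theory Euler class of the universal line
bundle is $1-L=t\,\omega(t)$, with $\omega(t)$ a unit in $\Gamma[[t]]$. On
$P^\infty$, the two character values of $\omega(t)$ are $\beta:=\omega(0)$ and
a unit $w'\equiv\beta$ mod 2, and those of $t$ are 0 and $2/w'$. Since $2/w'$
must be a root of the cubic, $w'=w$. Thus $\cO\to R_\Gamma$ sends $F$ to
$(F_0,\ldots,F_3)$. Let $g=\beta/w\in1+2\Gamma$. The Adams operation $\psi^3$
of $K$ acts on $\Gamma$, fixing $\cB$ and sending $g$ to $3g$.

For $W=2(n_1,n_2,n_3)$, put $n_0=n_1+n_2+n_3$, and write
$g^{\mathbf n}=(g^{n_0},\ldots,g^{n_3})$. The Thom classes $U$ and $U_K$ of $W$
in $E$-theory and $K$-theory differ by $\prod\omega(x_j)^{n_j}$. This and the
usual formula for Adams operations on a Thom class give
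\begin{equation}\label{thom}
U_K=w^{n_0}g^{\mathbf n}\,U,\qquad
\psi^kU_K=k^{\mathbf n}U_K\quad(k\text{ odd}).
\end{equation}

\begin{lem}\label{AS}
Let $\tilde s=(g^2-1)/4$. Then $\tilde s=s+2\gamma_1$ for some
$\gamma_1\in\Gamma$, and $\psi^3\gamma_1-\gamma_1$ is a unit.
\end{lem}
\begin{proof}
In the parameter $u=-t$, the invariant differential of the curve is
$(1+vu+v^2u^2+(v^3+2)u^3+\cdots)\,du$ \cite[IV.1]{Si}, and $dL/L$ is $\beta$
times this. Write $L=\prod_{n\ge1}(1-c_nu^n)^{-1}$ with $c_n\in\Gamma$.
Comparing coefficients gives
$$c_1=\beta,\qquad \beta^2+2c_2=\beta v,\qquad
\beta^4+2c_2^2+4c_4=\beta(v^3+2).$$
Put $\beta=v(1+2a)$. Then $c_2=-\beta va$, and the last equation taken mod 4
says that $v^3(a+a^2)\equiv1$ mod 2. Thus $\beta^2\equiv v^2(1+4s)$ mod 8. As
$v^2\equiv w^2$ mod 8, we obtain $\tilde s\equiv s$ mod 2. Since
$\psi^3\tilde s=9\tilde s+2$, we have $\psi^3\gamma_1-\gamma_1=1+4\tilde s$.
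\end{proof}

\begin{lem}\label{expand}
Let $\kappa\in\Q_2^4$ satisfy $(k^{\mathbf n}-1)\kappa\in R_{\Z_2}$ for $k=-1$
and $k=3$. Then there are $\lambda\in R_{\Z_2}$ and $\mu\in\Z_2^4$ such that
$$\kappa g^{\mathbf n}\equiv\kappa+\tfrac12\lambda s+\mu s^2+\lambda\gamma_1
\mod R_\Gamma.$$
If all $n_h$ are even, this holds mod $2R_\Gamma$, with
$\lambda_h=4n_h\kappa_h$ and $\mu_h=\lambda_h(\frac{n_h}2-1)$.
\end{lem}
\begin{proof}
Write $g=1+2\gamma$, so that $\tilde s=\gamma+\gamma^2$. If $n_h$ is even,
define $\lambda_h$ and $\mu_h$ as stated, and let $\xi_h=0$. The hypothesis for
$k=3$ gives $\lambda_h\in\Z_2$. For $j\ge1$, the coefficient of $\tilde s^j$ in
$\kappa_h(1+4\tilde s)^{n_h/2}$ is
$\lambda_h\frac{4^j}{8j}\binom{n_h/2-1}{j-1}$, which is divisible by 8 when
$j\ge3$. If $n_h$ is odd, then $\xi_h:=2\kappa_h\in\Z_2$ by the hypothesis for
$k=-1$, and we put $\lambda_h=4(n_h-1)\kappa_h$ and $\mu_h=0$. In both cases,
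$$\kappa_hg^{n_h}\equiv\kappa_h+\xi_h\gamma+\tfrac12\lambda_h\tilde s
+\mu_h\tilde s^2,$$
mod 8 for even $n_h$ and mod 4 for odd $n_h$.

The same congruences hold with $g$ replaced by any odd integer. Replacing it by
$-1$ shows that $\xi\in R_{\Z_2}$, and then replacing it by 3 shows that
$\lambda\in R_{\Z_2}$. Now substitute $\tilde s=s+2\gamma_1$, noting that
$\tilde s^2\equiv s^2$ mod 4. This gives the first claim. If all $n_h$ are
even, then $(n_h-2)_h\in R_{\Z_2}$ by (\ref{lattice}). Hence
$4\mu\in2R_{\Z_2}$, which gives the second.
\end{proof}

Finally we bring in complex conjugation. The group $C_2$ acts on $E$ and $K$
through the inverse maps of their formal groups, and diagonally on $E'$. Call a
2-local spectrum $T$ with $C_2$-action \emph{standard} if $\pi_*T$ is
torsion-free and concentrated in even degrees, and $C_2$ acts on $\pi_{2k}T$ by
$(-1)^k$. The three spectra just named are standard. For standard $T$, let
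$$\delta:\pi_0T\to H^3(C_2;\pi_2T)=\pi_2T/2$$
be the differential $d_3$ of the homotopy fixed point spectral sequence. For
$E$-modules we identify $\pi_2$ with $\pi_0$ by the periodicity class
determined by $t$.

Hahn and Shi \cite{HS} proved that $E$ is Real oriented, and that $E_0$ and a
periodicity class in the degree of the regular representation consist of
permanent cycles. Restricting a Real orientation to
$P^\infty\subset CP^\infty$ gives a permanent cycle which generates
$E^0(P^\infty)$ as an $E_0$-algebra. So all elements of $E^0(P^\infty)$, and of
$\cO$, are permanent cycles.

\begin{lem}\label{d3}
Let $W=2(n_1,n_2,n_3)$ with all $n_j$ even. Let $\eps_j\in\{0,1\}$ be the
parity of $n_j/2$, and let $\chi=\sum_{j=1}^3\eps_j(x_j^2-v)\in\cO$. Then the
function spectra $F(BV^W,E)$ and $F(BV^W,E')$ are standard, and in both of them
$\delta(fU)=\chi fU$ for all $f$.
\end{lem}
\begin{proof}
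The derivation $\delta$ vanishes on $\cO$. It vanishes on $\Gamma$, since
$\Gamma/2$ is ind-\'etale over $E_0/2$, and hence on $R_\Gamma$. By
multiplicativity it remains to treat the Thom class $U$ of $4\sigma$ over
$P^\infty$ in $E$-theory. Conjugation multiplies $U$ by the square of the power
series $[-1](t)/t$. This series takes the values $\pm1$ at the 2-torsion
points, so $U$ is invariant.

Write $\delta U=\chi'U$, with $\chi'\in\F_2[[v]][t]/(t^2(t^2+v))$. Restricting
to the zero section gives $t^2\chi'=\delta(t^2)=0$, so $\chi'$ is a multiple of
$t^2+v$. On the other hand, $4\sigma$ is a Spin bundle. Thus $U_K$ is the
square of the Bott class times a Thom class from $KO$. In the spectral sequence
for $KO$, $d_3$ takes the square of the Bott class to its cube, and so
$\delta U_K=\beta U_K$ in $E'$-theory. Therefore $\chi'$ maps to
$\beta\equiv v$ in $E'^0(P^\infty)/2=(\Gamma/2)[t]/(t^2)$, which means that
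$\chi'\equiv v$ mod $t^2$. The two conditions force $\chi'=t^2+v$.
\end{proof}

\section{The Hopf construction of an axial map}\label{Hopfsec}
In this section we prove Theorem \ref{cong}. Let $M(W)$ be the $V$-fixed point
spectrum of the genuine $V$-spectrum $S^{-W}$. It maps naturally to
$F(BV^W,S)$, and hence to $F(BV^W,T)$ for any ring spectrum $T$. The inclusion
$a_j:S^0\to S^{\sigma_j}$ induces maps $M(W)\to M(W-\sigma_j)$. In $E$-theory,
after Thom isomorphisms, $a_j^2$ is multiplication by $x_j$. Geometric fixed
points give an isomorphism \cite[Appendix A]{GM}
\begin{equation}\label{rat}
\pi_kM(W)\otimes\Q\cong\bigoplus_{H\le V}
\bigl(\pi_k(S^{-W^H})\otimes\Q\bigr)^{V/H}.
\end{equation}

Let $W=(A,B,-N)$ be one of the axial triples of \ref{cong}. Then $A$, $B$, and
$|W|$ are at least 2, and $N\ge A$ by the Borsuk--Ulam theorem. The dimensions
of the $W^H$ are $0$, $A$, $B$, $-N$, and $|W|$. So
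$\pi_{-1}M(W)\otimes\Q=0$, and $\pi_0M(W)\otimes\Q$ is spanned by a class
$\zeta$ which has degree 1 on $V$-fixed points and restricts to 0 on all proper
subgroups.

\begin{prop}\label{hopf}
There is $\phi\in\pi_0(M(W);\Q/\Z)$ such that $a_2^n(\phi-\zeta)=0$ and
$a_1^n\phi=0$ for all large $n$.
\end{prop}
\begin{proof}
Extend the given $V$-map bihomogeneously to $f:\R^A\times\R^B\to\R^N$. The
proper map
$$(u,u')\mapsto(|u|^2-|u'|^2,\ 2f(u,u'))$$
defines a $V$-map $\theta:S^{A\sigma_1+B\sigma_2}\to S^{1+N\sigma_3}$, which
represents an element of $\pi_{-1}M(W)$. This element is rationally trivial,
and a rational nullhomotopy determines a class
$\phi\in\pi_0(M(W);\Q/\Z)$.

The restrictions of $\theta$ to $S^{A\sigma_1}$ and $S^{B\sigma_2}$ land in the
arcs $[0,\infty]$ and $[-\infty,0]$. Contracting these arcs to the basepoint
gives integral nullhomotopies of the restrictions. Their differences from the
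rational nullhomotopy are rational classes $f_1$ and $f_2$ which reduce to
$a_2^B\phi$ and $a_1^A\phi$. On $S^0$, the two integral nullhomotopies together
form the inclusion $S^1\subset S^{1+N\sigma_3}$. Hence the degrees of $f_1$ and
$f_2$ on $V$-fixed points differ by $\pm1$. After adding a multiple of $\zeta$
to $\phi$, and changing sign if necessary, these degrees are 1 and 0.

We claim that $a_2f_1=a_2^{B+1}\zeta$. In (\ref{rat}), the components at $V$
agree, those at $H_2$ and the trivial group are killed by $a_2$, and those at
$H_1$ and $H_3$ lie in zero groups. In the same way, $a_1f_2=0$.
\end{proof}

After all the $a_j$ are inverted, $\zeta$ becomes $a_1^{-A}a_2^{-B}a_3^{N}$.
This determines the $D$-component of its image in $E$-theory. The other
components are 0.

\begin{proof}[Proof of Theorem \ref{cong}.a]
Here $W=2(n_1,n_2,n_3)$ with $n_0=3i-1$. The image of $\zeta$ is $\ell U$,
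where $\ell_D=x^{-n_1}y^{-n_2}z^{-n_3}$. Since $E^1(BV^W)$ and $K^1(BV^W)$
vanish, the images of $\phi$ are reductions of rational classes $FU$ and
$\kappa U_K$. By \ref{hopf}, $y^n(F-\ell)$ and $x^nF$ lie in $\cO$ for large
$n$.

As $\phi$ comes from the sphere spectrum, its image in $K$-theory is fixed by
the Adams operations. By (\ref{thom}), Lemma \ref{expand} applies to $\kappa$.
The two images of $\phi$ agree in $E'$-theory, and so
$$(F_0,\ldots,F_3)\equiv w^{3i-1}\kappa g^{\mathbf n}\equiv
G:=w^{3i-1}(\kappa+\tfrac12\lambda s+\mu s^2)\mod R_\Gamma.$$
Now $r(G)$ is $4\mu_0$ if $i=3$, and 0 if $i>3$. By \ref{recip} and
(\ref{binom}), $2^{-i}\binom{p+q}p\in2\Z_2$.
\end{proof}

For part (b) we gain a factor of 2 from the $C_2$-action, by means of the next
lemma.

\begin{lem}\label{real}
Let $T$ be standard and let $\phi\in\pi_0(T^{hC_2};\Q/\Z)$. There are
$f\in\pi_0T\otimes\Q$ and $f'\in\pi_2T$ with the following property. Suppose an
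equivariant map from $T$ to a standard spectrum $T'$ sends $\phi$ to the
reduction of a rational class, whose underlying class is
$\ell\in\pi_0T'\otimes\Q$. Then the images of $f$ and $f'$ satisfy
$f-\ell\in\pi_0T'$ and $\delta(f-\ell)\equiv f'$ mod $2$.
\end{lem}
\begin{proof}
Let $P$ be the Postnikov section of $T$ with homotopy groups $\pi_0T$ and
$\pi_2T$, and let $J(T)=\pi_0((P\wedge S\Q/\Z)^{hC_2})$. The class $\phi$ has a
natural image in $J(T)$. The Bockstein identifies
$H^2(C_2;\pi_2T\otimes\Q/\Z)$ with $H^3(C_2;\pi_2T)$, so there is a natural
exact sequence
$$0\to\pi_2T/2\to J(T)\to\pi_0T\otimes\Q/\Z.$$
The projection of $\pi_0T\otimes\Q$ onto the last group lifts to the natural
map
$$j:\pi_0T\otimes\Q=\pi_0((P\wedge S\Q)^{hC_2})\to J(T).$$

Smash the cofiber sequence $\Sigma^2H\pi_2T\to P\to H\pi_0T$ with
$S\to S\Q\to S\Q/\Z$ and take homotopy fixed points. In the resulting
$3\times3$ diagram, for $a\in\pi_0T$, the Bockstein of $j(a)$ agrees up to sign
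with the boundary of $a$ in the first sequence. That is, $j(a)=\delta(a)$.

Write the image of $\phi$ as $j(f)-f'$. In $J(T')$ we then have
$j(f-\ell)=f'$, and both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cong}.b]
Let $n_j=d_j+k_j$ and $W'=W+(k_1,k_2,k_3)=2(n_1,n_2,n_3)$. All $n_j$ are even,
and the $\eps_j$ are those of \ref{d3}. We first move $\phi$ from $W$ to $W'$.

The Thom space of $\sigma$ over $P^\infty$ is $P^\infty$. Choose a reduced
class $\hat t\in(E^{hC_2})^0(P^\infty)$ which lifts $t$. Let $\eta$ be the
reduced stable cohomotopy class of $P^\infty$ given by the element $2-[\Z/2]$
of the Burnside ring. Its image in $K$-theory is $1-\sigma$, which freely
generates $\widetilde{E'}{}^*(P^\infty)$. So multiplication by $\eta$ is an
equivariant equivalence $E'\to F(P^\infty,E')$, and in $E'^{hC_2}$-cohomology
$\hat t=c\eta$, where $c\in\pi_0E'^{hC_2}$ lifts $w^{-1}$. Pull these classes
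back to classes $\hat t_j$ and $\eta_j$ on $BV^{\sigma_j}$, and set
$$\phi'=\phi\prod\hat t_j^{\,k_j}\in\pi_0(F(BV^{W'},E)^{hC_2};\Q/\Z).$$
Let $fU$ and $f'U$ be the classes which \ref{real} associates to $\phi'$, and
put
$$F=\tfrac12(\chi f-f')\in\cO[\tfrac12].$$

The class underlying $\zeta\prod\hat t_j^{\,k_j}$ is $\ell'U$, where $\ell'$ is
supported on $D$ and $\ell'_D=\prod x_j^{k_j-n_j}=\prod x_j^{-d_j}$. Let
$\ell=\frac12\chi\ell'$. We apply \ref{real} to the maps $a_2^{8n}$ and
$a_1^{8n}$, which do not alter $\chi$. By \ref{hopf} and \ref{d3},
$y^{4n}(F-\ell)$ and $x^{4n}F$ lie in $\cO$ for large $n$. On $D$ we have
$\frac12\chi=\sum\eps_j/x_j$, so (\ref{binom}) gives
$$\tfrac12\rho_1(\ell_D)=\pm2^{-i}\Bigl(\eps_1\tbinom{p+q+1}{p+1}
+\eps_2\tbinom{p+q+1}p-\eps_3\tbinom{p+q}p\Bigr).$$
By \ref{recip}, it remains to find $G\in\cB[\frac12]^4$ which is congruent to
$(F_0,\ldots,F_3)$ and has $r(G)\in2\Z_2$.

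The bundle $W'$ is Spin, its dimension is divisible by 4, and all
representations of $V$ are real. So $KO^1(BV^{W'})=0$ by the Atiyah--Segal
completion theorem. Hence the image of $\phi\prod\eta_j^{k_j}$ in 2-adic
$KO$-theory is the reduction of a rational class. Let $\kappa U_K$ be the
complexification of that class. Since $\phi\prod\eta_j^{k_j}$ comes from the
sphere spectrum, \ref{expand} applies to $\kappa$. Moreover,
\begin{equation}\label{int}
\kappa_0,\kappa_j\in\Z_2\quad\text{if }k_j=1,
\end{equation}
because the restriction of $\eta_j$ to $H_j$ lies in $K^{-1}(BH_j)=0$.

In $E'^{hC_2}$-cohomology, $\phi'$ is therefore the reduction of a rational
class. Since $n_0-\sum k_j=3i-2$, its underlying class is
$w^{3i-2}\kappa g^{\mathbf n}U$. By \ref{real}, \ref{d3}, and \ref{expand},
$$(F_0,\ldots,F_3)\equiv G+\tfrac12\chi\lambda w^{3i-2}\gamma_1\mod R_\Gamma,
\qquad G:=\tfrac12\chi w^{3i-2}(\kappa+\tfrac12\lambda s+\mu s^2).$$
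Everything here except $\gamma_1$ is fixed by $\psi^3$. Applying $\psi^3-1$ and
using \ref{AS}, we find
\begin{equation}\label{chil}
\chi\lambda\in2R_\Gamma.
\end{equation}
Thus the term involving $\gamma_1$ may be dropped.

Put $\eps_0=\eps_1+\eps_2+\eps_3$, so that $\eps_h\equiv n_h/2$ mod 2 for all
four values of $h$. By (\ref{vw}), $\chi_h=w(\eps_0-4\eps_hs)$. Hence $r(G)$ is
the coefficient of $s^i$ in
$$\tfrac14\Bigl(\sum_{h=0}^3Q_h+8sQ_0\Bigr),\qquad
Q_h=(\eps_0-4\eps_hs)(\kappa_h+\tfrac12\lambda_hs+\mu_hs^2).$$
This is 0 for $i\ge5$, and $-8\eps_0\mu_0$ for $i=4$. For $i=3$ it is congruent
mod 2 to $\sum\eps_h\mu_h$, and each
$\eps_h\mu_h\equiv\lambda_h\frac{n_h}2(\frac{n_h}2-1)$ is even. For $i=2$,
$$r(G)=\tfrac14\sum_h(\eps_0\mu_h-2\eps_h\lambda_h)
+\eps_0\lambda_0-8\eps_0\kappa_0.$$
In this case $\sum d_j=4$, so by hypothesis exactly two $k_j$ equal 1. Then
$n_0=6$ and $\eps_0$ is odd, so $\chi$ is a unit in $R_\Gamma$. Now
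(\ref{chil}) and (\ref{lattice}) give $\sum\lambda_h\equiv0$ mod 8. By
(\ref{int}), three of the $\lambda_h=4n_h\kappa_h$ are divisible by 8. So all
four are, as are the $\mu_h$. Since also $\kappa_0\in\Z_2$, we conclude that
$r(G)\in2\Z_2$.
\end{proof}

\section{Proof of Theorem \ref{imm}}\label{immsec}
We will express the complete obstruction to an immersion in terms of classes
whose orders are bounded by a classical theorem, and then use the ring $D$ to
estimate the coefficients. Homotopy groups in this section are 2-completed.

For $A\ge0$, let $P_{-A}$ be the Thom spectrum of $-A\sigma$ over $P^\infty$.
Let $\iota\in\pi_{-1}(P_{-A})$ be the boundary of $1\in\pi_0(S^0)$ in the
cofiber sequence
\begin{equation}\label{C2}
P_{-A}\to(S^{-A\sigma})^{\Z/2}\to S^0.
\end{equation}
Up to sign, it is the image of the Atiyah dual of $P^{A-1}_+\to S^0$. Its order
is the least positive fixed-point degree of a stable equivariant map
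$S^{A\sigma}\to S^0$. This is a power of 2, determined by Landweber
\cite{Lan}; see also \cite{GI}. His theorem says that, for $a\ge1$,
\begin{equation}\label{BL}
2^a\iota=0\iff A\le\varrho(a):=
\begin{cases}2a-1&a\equiv0,1\text{ mod }4,\\
2a-2&a\equiv2\text{ mod }4,\\
2a-3&a\equiv3\text{ mod }4.\end{cases}
\end{equation}

Let $X(W)=BV^{-W}$. If $W'\ge W$ in each coordinate, the $a_j$ give a map
$X(W')\to X(W)$. For $W=(A,B,-N)$ with $A,B,N\ge0$, let
$e(W)\in\pi_{-2}X(W)$ be the image of
$\iota\wedge\iota\in\pi_{-2}X(A,B,0)$. These classes are compatible as $W$
varies.

\begin{lem}\label{euler}
If $|W|\le\min(A,B)$, $A+B<2N$, and $e(W)=0$, then $W$ is axial.
\end{lem}
\begin{proof}
Let $Y=P^{A-1}\times P^{B-1}$. Atiyah duality identifies the stable cohomotopy
Euler class of $N\sigma_3$ over $Y$ with an element of $\pi_{-2}(Y^{-W})$ which
maps to $e(W)$. The first inequality makes
$\pi_{-2}(Y^{-W})\to\pi_{-2}X(W)$ an isomorphism. Nothing is lost by
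completing, since $\iota$ has 2-power order. So the Euler class vanishes. As
$\dim Y<2(N-1)$, this implies that $N\sigma_3$ has a nowhere zero section over
$Y$ \cite[II.4]{CJ}. Such a section gives the required $V$-map.
\end{proof}

\begin{prop}\label{segal}
There are classes $b_1,b_2,b_3\in\pi_{-2}X(W)$, defined compatibly for all
$W=(A_1,A_2,A_3)\ge0$, with the following properties.
\begin{itemize}
\item[a.] The order of $b_j$ divides that of $\iota\in\pi_{-1}(P_{-A_j})$. In
particular, $b_j=0$ if $A_j=0$.
\item[b.] If $A_3=0$, then $b_2=\pm\iota\wedge\iota$ in
$\pi_{-2}(P_{-A_1}\wedge P_{-A_2})$. The same holds with the subscripts $2$ and
$3$ interchanged.
\item[c.] If $|W|>2$, then for large $n$ the image of
$\pi_{-2}X(n,n,n)\to\pi_{-2}X(W)$ is generated by $b_2$ and $b_3$.
\end{itemize}
\end{prop}
\begin{proof}
Let $Q(W)=(\widetilde EV\wedge S^{-W})^V$. Separating isotropy groups gives
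natural cofiber sequences
$$X(W)\to M(W)\to Q(W),\qquad\bigvee_{j=1}^3P_{-A_j}\to Q(W)\to S^0.$$
The $j$th wedge summand is
$(S(\infty\sigma_j)_+\wedge\widetilde EV\wedge S^{-W})^V$. Inverting the two
Euler classes other than $a_j$ maps the second sequence to (\ref{C2}), so the
boundary of $1\in\pi_0(S^0)$ is $(\iota,\iota,\iota)$. Thus $\pi_{-1}Q(W)$ is
the quotient of $\bigoplus\pi_{-1}(P_{-A_j})$ by this element. Let $b_j$ be the
image of the $j$th $\iota$ under the boundary
$\pi_{-1}Q(W)\to\pi_{-2}X(W)$. Then (a) holds, and $b_1+b_2+b_3=0$.

Suppose $A_3=0$. If we smash with $S(\infty\sigma_2)_+$ before taking fixed
points, the first sequence becomes the smash product of (\ref{C2}), for
$A=A_1$, with $P_{-A_2}$. This proves (b).

By the Segal conjecture \cite{AGM,Ca}, $M(W)\to F(BV^W,S)$ is a 2-adic
equivalence. The colimit of the Thom spaces $BV^{(n,n,n)}$ is contractible, so
the homotopy limit of the $M(n,n,n)$ is 2-adically trivial. All the homotopy
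groups here are finitely generated $\Z_2$-modules, so inverse limits are exact.
It follows that $\lim\pi_{-2}X(n,n,n)$ is a quotient of
$\bigoplus_{j}\lim\pi_{-1}(P_{-n})$. By Lin's theorem \cite{Lin}, each summand
is $\Z_2$, generated by $\iota$. So the limit is generated by the $b_j$. When
$|W|>2$, the group $\pi_{-2}X(W)$ is finite. The images in (c) therefore
stabilize, and by compactness the stable image is the image of the limit.
\end{proof}

Fix $\al\ge2$, and let $W_1=(4\al+2,4\al+2,4\al+2)$. Choose $n\ge4\al+2$ as in
\ref{segal}.c for $W_1$, and let $Y=P^{4n}\times P^{4n}$. Choose $k$ so that
$2^k>4n$ and each $2^k\sigma_j$ is stably trivial over $Y$. This is our
$k(\al)$. Let $m=2^km'$ with $\al(m')=\al$, and put $W_m=(2m,2m,-4m)$.

A trivialization of $W_m$ over $Y$ gives equivalences
$Y^{-W-W_m}\simeq Y^{-W}$ which commute with the $a_j$. For
$0\le W\le(n,n,n)$, the groups $\pi_{-2}$ are unchanged on replacing $Y$ by
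$BV$. So the classes $e(W+W_m)$ correspond to compatible classes
$e'(W)\in\pi_{-2}X(W)$. By \ref{segal}.c there are integers $c_2$ and $c_3$
such that
\begin{equation}\label{comb}
e'(W)=c_2b_2+c_3b_3\qquad\text{for all }0\le W\le W_1.
\end{equation}

\begin{lem}\label{coef}
$\nu(c_2)\ge\al$ and $\nu(c_3)\ge\al-1$.
\end{lem}
\begin{proof}
Recall that $E_{-1}(P^\infty)$ is the cokernel of
$E^0(P^\infty)\to E^0(P^\infty)[t^{-1}]$, with the fundamental class of
$P^{2a-1}$ corresponding to $t^{-a}$. By the K\"unneth theorem, the torsion
subgroup of $E_{-2}(BV)$ is the tensor square of this module. Tensoring it over
$\cO$ with $D$ gives
$$H=D[(xy)^{-1}]\big/\bigl(D[x^{-1}]+D[y^{-1}]\bigr).$$
If $W$ has even coordinates and $|W|>2$, the Hurewicz map and the Thom
isomorphism thus give a homomorphism $\mathsf h:\pi_{-2}X(W)\to H$. Its
construction is symmetric in the three characters, and
$$\mathsf h(e(2a,2b,-2c))=\pm z^cx^{-a}y^{-b}.$$
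The trivialization of $W_m$ changes the Thom class by a unit of $E^0(Y)$, which
lifts to a unit of $\cO$. Hence $\mathsf h(e'(W))$ and $\mathsf h(e(W+W_m))$
have the same order.

Consider $W_2=2(2\al+1,\al+1,0)$ and $W_3=2(2\al+1,0,\al+1)$. By (\ref{comb})
and \ref{segal}.a, $e'(W_j)=c_jb_j$. At $W_2$, \ref{segal}.b and the relation
$2=xyz$ give
$$2^\al\mathsf h(b_2)=\pm\frac{(x+y)^\al}{x^{\al+1}y}=\pm\frac1{xy}.$$
This is nonzero, since $x,y$ is a regular sequence in $D$. By symmetry,
$2^\al\mathsf h(b_3)\ne0$ at $W_3$.

On the other hand, the classes $\mathsf h(e(W_j+W_m))$ are, up to sign,
$$\frac{(x+y)^{2m}}{x^{m+2\al+1}y^{m+\al+1}}\qquad\text{and}\qquad
\frac{(x+y)^{2m-\al-1}}{x^{m+2\al+1}y^{m}}.$$
Each is a combination of monomials of degree $-3\al-2$. Every such monomial is
killed in $H$ by $2^{\al+1}=(xyz)^{\al+1}$. Let $\binom{a+b}ax^ay^b$ be a term
of the numerator which contributes. Let $a'$, $b'$, and $c'$ be the integer
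parts of $a/2^k$, $b/2^k$, and $(a+b)/2^k$. Legendre's formula gives
$\nu\binom{a+b}a\ge\nu(c'!/(a'!\,b'!))$.

In the first fraction, $c'=2m'$ and $a',b'\le m'$, so this exponent is at least
$\nu\binom{2m'}{m'}=\al$. In the second, $c'=2m'-1$, $a'\le m'$, and
$b'\le m'-1$, so it is at least $\al-1$. Thus $2c_2\mathsf h(b_2)=0$ at $W_2$,
and $4c_3\mathsf h(b_3)=0$ at $W_3$. Since these $\mathsf h(b_j)$ have order at
least $2^{\al+1}$, the lemma follows.
\end{proof}

Now take $W=(\varrho(\al),\varrho(\al),\varrho(\al-1))\le W_1$. By (\ref{BL})
and \ref{segal}.a, we have $2^\al b_2=0$ and $2^{\al-1}b_3=0$ in
$\pi_{-2}X(W)$. Hence $e'(W)=0$ by (\ref{comb}) and \ref{coef}. By
\ref{euler}, $W+W_m$ is axial, and so by \cite{AGJ}
$$P^{2m+\varrho(\al)-1}\subseteq\R^{4m-\varrho(\al-1)-1}.$$
Substituting the values of $\varrho$ from (\ref{BL}) gives the four immersions
of Theorem \ref{imm}. When $\al\ge4$, the first is best possible by
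\ref{main}.b, and the second and third are best possible by \ref{main}.a.

\end{document}
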